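\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar{\partial}}
\newcommand{\Rm}{\mathrm{Rm}}

\begin{document}

\title{Sharp curvature bounds for Ricci flat K\"ahler metrics with crossing edge singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove a sharp pointwise bound for the curvature tensor of a K\"ahler-Einstein metric with cone angles less than $2\pi$ along a divisor with simple normal crossings. The curvature is bounded if no angle exceeds $\pi$, and it is always square integrable.
\end{abstract}
\maketitle

\section{Introduction}

Let $D = D_1 + \dots + D_N$ be a divisor with simple normal crossings in a compact K\"ahler manifold $(M,\omega_0)$ of dimension $n$. For each $j$, fix a number $\beta_j \in (0,1)$ and a section $s_j$ of a Hermitian line bundle $\Lambda_j$ which cuts out $D_j$. Near a given point we can relabel the components and choose coordinates $(z_1,\dots,z_\ell,w_1,\dots,w_{n-\ell})$ in which the components through the point are $D_j = \{z_j=0\}$. A K\"ahler metric on $M \setminus D$ has \emph{cone angles $2\pi\beta_j$} if it is uniformly equivalent, near each point, to the flat metric
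\begin{equation}
\label{model}
\Omega = \ddb \big( |z_1|^{2\beta_1} + \dots + |z_\ell|^{2\beta_\ell} + |w|^2 \big).
\end{equation}

Brendle \cite{Brendle} constructed Ricci flat metrics of this kind with bounded curvature, assuming that $D$ is smooth and $\beta < \frac12$. We estimate the curvature without either assumption.

\begin{theorem}
\label{main.theorem}
Suppose that $c_1(M) = \sum_j (1-\beta_j) \, c_1(\Lambda_j)$, and put $\mu_j = |s_j|^{-\max\{0,2\beta_j-1\}}$. Then the class of $\omega_0$ contains a Ricci flat K\"ahler metric with cone angles $2\pi\beta_j$, and its curvature tensor satisfies
\begin{equation}
\label{main.estimate}
|\Rm| \leq C \, \Big( 1 + \sum_j \mu_j + \sum_{j<k} \mu_j \, \mu_k \Big)
\end{equation}
on $M \setminus D$. In particular, writing $\beta = \max_j \beta_j$:
\begin{itemize}
\item If $\beta \leq \frac12$, the curvature is bounded.
\item If $\beta > \frac12$, the curvature lies in $L^p$ for all $p < \frac{2\beta}{2\beta-1}$. This range always includes $p=2$.
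\end{itemize}
\end{theorem}

The existence of the metric is due to Guenancia and P\u{a}un \cite{GP}; what is new is (\ref{main.estimate}). Only products of two weights occur, however many components meet at a point. The estimate is local, and it holds for every Einstein constant.

\begin{theorem}
\label{local.theorem}
Let $U$ be a neighborhood of $0 \in \mathbb{C}^n$, and let $\omega$ be a K\"ahler-Einstein metric on $U \setminus \{z_1 \cdots z_\ell = 0\}$ which is uniformly equivalent to $\Omega$. Then (\ref{main.estimate}) holds near $0$, with $\mu_j = |z_j|^{-\max\{0,2\beta_j-1\}}$.
\end{theorem}

The terms $\mu_j$ cannot be improved. De Borbon \cite{deBorbon1} showed that the rate $|s|^{1-2\beta}$ is attained when $D$ is smooth, $\beta>\frac12$, and the normal sequence of $D$ does not split. Smooth hypersurfaces of degree greater than $2n+2$ in $\mathbb{CP}^n$, $n \geq 2$, give Ricci flat examples. We show that the products in the local estimate cannot be improved either.

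\begin{theorem}
\label{example}
Let $n=\ell=2$ and $\beta_1,\beta_2 \in (\frac12,1)$. There is a Ricci flat metric as in Theorem \ref{local.theorem} such that $|\Rm| \geq c \, |z_1|^{1-2\beta_1} \, |z_2|^{1-2\beta_2}$, with $c>0$, along a sequence of points tending to $0$.
\end{theorem}

For a smooth divisor, Theorem \ref{main.theorem} is known. Brendle's proof builds on Donaldson's Schauder estimate \cite{Donaldson}. Jeffres, Mazzeo, and Rubinstein \cite{JMR} treated all angles and obtained a polyhomogeneous expansion, from which Song and Wang \cite{SW} deduced the bound $|\Rm| \leq C+C \, |s|^{1-2\beta}$. For normal crossings, existence was proved by Campana, Guenancia, and P\u{a}un \cite{CGP} for $\beta_j \leq \frac12$, and in \cite{GP} in general; another approach was announced by Mazzeo and Rubinstein \cite{MR}. The potential is of class $\mathcal{C}^{2,\alpha,\beta}$ by \cite{GP}, and Schauder estimates were established by Guo and Song \cite{GS} and by de Borbon and Edwards \cite{dBE}. These results control two derivatives of the potential. As far as we know, neither boundedness for $\beta_j \leq \frac12$ nor square integrability of the curvature has been proved at the crossings, apart from special cases such as orbifolds. For instance, the recent proof of the Miyaoka-Yau inequality in \cite{deBorbon2} is arranged so as to avoid any control of the full curvature tensor. We do not obtain an asymptotic expansion at the crossings, and we do not use one.

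The proof is an iteration over scales. At each step we approximate the potential by a harmonic function, and remove the terms of low degree by a holomorphic change of coordinates. This strategy comes from Hein and Sun \cite{HS} and Chiu and Sz\'ekelyhidi \cite{CS}, and the passage from one model cone to another is as in \cite{dBE}. In order to reach the curvature, we go beyond harmonic functions of quadratic growth and remove all terms of degree less than $4$ which do not contribute to it. In order to get the sharp weights, we assign a separate size to each angular derivative of the potential of order at most two.

In Section \ref{linear.theory}, we collect facts about elliptic equations with measurable coefficients. In Section \ref{harmonic}, we describe the harmonic functions of $\Omega$ and identify those which come from changes of coordinates.

In Section \ref{angular}, we show that the angular derivatives of a small solution of the Monge-Amp\`ere equation are almost harmonic. We work in $L^1$, so no Schauder theory is required. The iteration is carried out in Section \ref{decay}, and in Section \ref{curvature} we convert it into a curvature bound by induction on $\ell$.

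Finally, Theorems \ref{main.theorem} and \ref{local.theorem} are proved in Section \ref{proof}, and Theorem \ref{example} in Section \ref{sharpness}.

\section{The linear theory}
\label{linear.theory}

Until the end of Section \ref{curvature} we work on $\mathbb{C}^n$, $n \geq 2$, with $D = \{z_1 \cdots z_\ell = 0\}$. Norms, gradients, and integrals refer to $\Omega$. We write
\[a_j = 1/\beta_j, \quad r_j = |z_j|^{\beta_j}, \quad \theta_j = \arg z_j, \quad \rho^2 = \sum_j r_j^2 + |w|^2, \quad B_R = \{\rho<R\}.\]
The dilations $\delta_t(z,w) = (t^{a_1} z_1,\dots,t^{a_\ell} z_\ell,tw)$ satisfy $\delta_t^* \Omega = t^2 \, \Omega$. Away from $D$, local branches of $\xi_j = z_j^{\beta_j}$, together with $w$, are holomorphic coordinates in which $\Omega$ is Euclidean. We call them flat coordinates.

In the real coordinates $(r_j e^{\sqrt{-1}\theta_j},w)$, the set $B_R$ is a round ball and $\Omega$ is uniformly equivalent to the Euclidean metric. Sobolev and H\"older spaces are defined in these coordinates. As $D$ has real codimension two, there are smooth cutoff functions $0 \leq \chi_i \leq 1$ which vanish near $D$, tend to $1$ off $D$, and satisfy $\nabla \chi_i \to 0$ in $L^2_{\rm loc}$.

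Let $T$ be a smooth closed real $(n-1,n-1)$-form on $B_R \setminus D$ with $K^{-1} \Omega^{n-1} \leq T \leq K \, \Omega^{n-1}$, and define
\[(\mathcal{L}_T v) \, \Omega^n = n \, \ddb v \wedge T.\]
Since $T$ is closed, $\mathcal{L}_T$ is a symmetric, uniformly elliptic operator in divergence form. For $T = \Omega^{n-1}$ it is the Laplacian $\Delta$ of $\Omega$. By a harmonic function we mean a $W^{1,2}_{\rm loc}$ weak solution of $\Delta v = 0$. Constants may depend on $n$, the $\beta_j$, $K$, and the radii involved.

\begin{lemma}
\label{removable}
Let $v$ be bounded and smooth on $B_R \setminus D$, and suppose that $\mathcal{L}_T v \geq f$ there, where $f \in L^1$. Then $v \in W^{1,2}_{\rm loc}(B_R)$, and the inequality holds weakly against bounded nonnegative $W^{1,2}$ functions with compact support in $B_R$.
\end{lemma}

\textbf{Proof.}
We may assume $v \geq 0$. Let $\eta$ be a cutoff function in $B_R$. Testing against $\chi_i^2 \eta^2 v$ gives
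\[\int \chi_i^2 \eta^2 \, |\nabla v|^2 \leq C \int v^2 \, |\nabla(\chi_i \eta)|^2 + C \int |f| \, v,\]
so $\chi_i \eta v$ is bounded in $W^{1,2}$. If $\psi$ is a test function as in the statement, then $\chi_i \psi \to \psi$ in $W^{1,2}$, and we can pass to the limit. \qed \medskip

Thus the De Giorgi-Nash-Moser theory (\cite{GT}, Chapter 8) applies across $D$. In particular, if $v$ is bounded and $\mathcal{L}_T v = 0$ off $D$, then for $R'<R$
\begin{equation}
\label{moser}
\sup_{B_{R'}} |v| + \|\nabla v\|_{L^2(B_{R'})} \leq C \, \|v\|_{L^1(B_R)}.
\end{equation}

\begin{proposition}
\label{approximation}
There is $\sigma \in (0,1)$ with the following property. Let $v$ be bounded and smooth on $B_R \setminus D$, with $\mathcal{L}_T v = f \in L^1$, and let $R'<R$. Then
\[\|\nabla v\|_{L^1(B_{R'})} \leq C \, \|v\|_{L^1} + C \, \|f\|_{L^1},\]
and there is a harmonic function $h$ on $B_{R'}$ such that
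\[\|v-h\|_{L^1(B_{R'})} \leq C \, \|T-\Omega^{n-1}\|_{L^2}^\sigma \, \|v\|_{L^1} + C \, \|f\|_{L^1}.\]
The norms on the right are taken over $B_R$.
\end{proposition}

\textbf{Proof.}
Let $B = B_{(R+R')/2}$, and solve $\mathcal{L}_T \hat{v} = 0$ with $v - \hat{v} \in W_0^{1,2}(B)$. We use the duality argument of \cite{LSW}. Given a bounded vector field $G$, the solution $\psi \in W_0^{1,2}(B)$ of $\mathcal{L}_T \psi = \operatorname{div} G$ satisfies $\sup |\psi| \leq C \sup |G|$ by \cite{GT}, Theorem 8.16. By Lemma \ref{removable},
\[\int_B \langle G,\nabla(v-\hat{v}) \rangle = -\int_B \psi f.\]
Hence $\|v-\hat{v}\|_{W^{1,1}(B)} \leq C \, \|f\|_{L^1}$. Meyers' higher integrability theorem \cite{Meyers} and the estimate (\ref{moser}) for weak solutions give
\[\|\nabla \hat{v}\|_{L^p(B_{R'})} \leq C \, \|\hat{v}\|_{L^1(B)} \leq C \, \|v\|_{L^1} + C \, \|f\|_{L^1}\]
for some $p>2$ depending only on the ellipticity and the dimension. The first assertion follows. Now let $h$ be harmonic with $\hat{v}-h \in W_0^{1,2}(B_{R'})$. Testing both equations against $\hat{v}-h$, we find that, on $B_{R'}$,
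\[\|\nabla(\hat{v}-h)\|_{L^2} \leq C \, \big\| \, |T-\Omega^{n-1}| \, |\nabla \hat{v}| \, \big\|_{L^2} \leq C \, \|T-\Omega^{n-1}\|_{L^2}^{1-2/p} \, \|\nabla \hat{v}\|_{L^p},\]
since $T$ is bounded. We take $\sigma = 1-2/p$ and apply the Poincar\'e inequality. \qed

\section{Harmonic functions of the model metric}
\label{harmonic}

The letters $I$ and $J$ will always denote subsets of $\{1,\dots,\ell\}$ with \emph{at most two} elements, the empty set included. Put
\[\gamma_j = \max\{0,2-a_j\} \in [0,1), \quad \gamma_I = \sum_{j \in I} \gamma_j, \quad \mu_I = \prod_{j \in I} r_j^{-\gamma_j}, \quad \Theta_I = \prod_{j \in I} \frac{\partial}{\partial \theta_j}.\]
In this notation, the estimate in Theorem \ref{local.theorem} reads $|\Rm| \leq C \sum_I \mu_I$. For a function $f$ on $B_1$ we define
\[[f]_I = \sum_{J \supseteq I} \|\Theta_J f\|_{L^1(B_1)}, \qquad [f] = [f]_\emptyset.\]
We abbreviate the subscripts $\{j\}$ and $\{j,k\}$ to $j$ and $jk$.

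For $\nu \in \mathbb{Z}^\ell$ and an integer $q \geq 0$, let $V_{\nu,q}$ be the space of functions
\[\Big( \prod_j r_j^{a_j |\nu_j|} \, e^{\sqrt{-1} \nu_j \theta_j} \Big) \, P(r_1^2,\dots,r_\ell^2,w,\bar{w}),\]
where $P$ is a polynomial which is homogeneous of degree $q$ in $(r,w,\bar{w})$. These functions are locally Lipschitz, and homogeneous under $\delta_t$ of degree
\[d(\nu,q) = \sum_j a_j \, |\nu_j| + q.\]
Let $\mathcal{H}_{\nu,q} \subset V_{\nu,q}$ consist of the harmonic elements.

\begin{lemma}
\label{expansion}
The spaces $\mathcal{H}_{\nu,q}$ are mutually orthogonal in $L^2(B_R)$ for every $R$. A harmonic function on $B_{1/2}$ lies in their closed span in $L^2(B_{1/4})$.
\end{lemma}

\textbf{Proof.}
Orthogonality on each sphere follows by integrating in $\theta$ if the $\nu$ differ, and from Green's formula if the degrees differ. A direct calculation shows that $\Delta$ maps $V_{\nu,q}$ into $V_{\nu,q-2}$, which is zero for $q<2$. Moreover, if $h$ is homogeneous and harmonic, then $\Delta(\rho^{2i+2} h)$ is a positive multiple of $\rho^{2i} h$. By induction on $q$, we obtain $V_{\nu,q} = \bigoplus_i \rho^{2i} \, \mathcal{H}_{\nu,q-2i}$. By Fourier expansion and the Stone-Weierstrass theorem, the $V_{\nu,q}$ span a dense subspace of $L^2(\partial B_1)$. Hence so do the $\mathcal{H}_{\nu,q}$. Finally, let $f$ be harmonic and $h \in \mathcal{H}_{\nu,q}$. By Green's formula, $c(t) = \int_{\partial B_1} (f \circ \delta_t) \, \bar{h}$ satisfies $t \, c' = d(\nu,q) \, c$, so it is a multiple of $t^{d(\nu,q)}$. This gives the expansion of $f$. \qed \medskip

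Let $P_{\nu,q}$ be the orthogonal projection of $L^2(B_{1/4})$ onto $\mathcal{H}_{\nu,q}$. It extends to $L^1(B_{1/4})$, and $P_{\nu,q} \Theta_j = \Theta_j P_{\nu,q} = \sqrt{-1} \, \nu_j P_{\nu,q}$. For an integer $i \geq 0$, let $f_i$ be the sum of the finitely many $P_{\nu,q} f$ with $i \leq d(\nu,q) < i+1$. By (\ref{moser}) and homogeneity, $\sup_{B_{1/4}} |f_i| \leq C \, \|f_i\|_{L^2(B_{1/2})} \leq C \, 2^i \, \|f_i\|_{L^2(B_{1/4})}$. Since $\int_{B_{1/4}} |f_i|^2 = \int_{B_{1/4}} f \bar{f}_i$, it follows that
\begin{equation}
\label{block}
\|f_i\|_{L^2(B_{1/4})} \leq C \, 2^i \, \|f\|_{L^1(B_{1/4})}.
\end{equation}
From now on, $\tau = \frac{1}{16}$. By (\ref{block}), $Hf = \sum_i f_i$ defines a bounded operator
\[H: L^1(B_{1/4}) \to L^2(B_\tau).\]
It commutes with each $\Theta_j$, and $Hf = f$ if $f$ is harmonic on $B_{1/2}$.

We call $(\nu,q)$ \emph{trivial} if $d(\nu,q)<4$ and one of the following holds: $\nu = 0$; or $\nu$ has exactly one nonzero entry and $q \leq 1$. There are finitely many trivial pairs. We define
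\[\Pi f = \sum_{\text{trivial}} P_{\nu,q} f, \qquad Lf = \tau^{-2} \, (Hf - \Pi f) \circ \delta_\tau.\]
Both operators preserve real functions, and $L$ maps $L^1(B_1)$ to itself.

\begin{proposition}
\label{linear.decay}
For all $m \geq 0$ and all $I$,
\[[L^m f]_I \leq C \sum_{J \supseteq I} \tau^{m(2-\gamma_J)} \, [f]_J,\]
where $C$ does not depend on $m$.
\end{proposition}

\textbf{Proof.}
It is enough to bound $\|\Theta_I L^m f\|_{L^1(B_1)}$ by the right hand side, for $m \geq 1$. We have
\begin{equation}
\label{powers}
\Theta_I L^m f = \sum_{\text{nontrivial}} \tau^{m(d(\nu,q)-2)} \, P_{\nu,q} \Theta_I f.
\end{equation}
By (\ref{block}) and orthogonality, the terms of degree at least $4$ have total $L^2(B_1)$ norm at most
\[C \sum_{i \geq 4} 8^i \, \tau^{m(i-2)} \, \|\Theta_I f\|_{L^1} \leq C \, \tau^{2m} \, \|\Theta_I f\|_{L^1}.\]
Consider one of the finitely many remaining terms. Then $\nu \neq 0$, and the term vanishes unless $I$ is contained in $\operatorname{supp} \nu = \{j: \nu_j \neq 0\}$. If $\operatorname{supp} \nu = \{j\}$, then $q \geq 2$, so the degree is at least $a_j+2$; in this case let $J = \{j\}$. Otherwise, choose $J = \{j,k\}$ with $I \subseteq J \subseteq \operatorname{supp} \nu$; the degree is then at least $a_j+a_k$. In both cases $d(\nu,q) \geq 4-\gamma_J$. Moreover, $P_{\nu,q} \Theta_I f$ is a fixed multiple of $P_{\nu,q} \Theta_J f$. So the term is bounded by $C \, \tau^{m(2-\gamma_J)} \, [f]_J$. \qed \medskip

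A \emph{logarithmic field} is a real vector field $Y = Z + \bar{Z}$, where
\[Z = \sum_j f_j \, z_j \, \frac{\partial}{\partial z_j} + \sum_s g_s \, \frac{\partial}{\partial w_s}\]
and $f_j,g_s$ are holomorphic. We denote by $\|Y\|$ the $C^1$ norm of these coefficients in the coordinates $(z,w)$, over the ball under consideration. Note that $|Y| \leq C \, \|Y\|$, and that each $\Theta_j$ is logarithmic. Let $\mathcal{T}$ be the finite dimensional space of real functions in the range of $\Pi$, with a fixed norm $|\cdot|$. The torus of rotations of $z_1,\dots,z_\ell$ acts on $\mathcal{T}$.

\begin{lemma}
\label{gauge}
Each $h \in \mathcal{T}$ can be written as $h = X_h(\rho^2) + p_h$, where $p_h$ is a pluriharmonic polynomial and $X_h$ is a logarithmic field with polynomial coefficients which vanishes at $0$ and preserves $\Omega^n$. The map $h \mapsto (X_h,p_h)$ can be chosen linear and equivariant under the torus.
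\end{lemma}

\textbf{Proof.}
For $Y$ as above, we have
\[Y(\rho^2) = 2 \operatorname{Re} \Big( \sum_j \beta_j \, f_j \, r_j^2 + \sum_s g_s \, \bar{w}_s \Big).\]
Up to conjugation, each monomial in $h$ is holomorphic or is one of
\[r_j^2, \quad w_s \, r_j^2, \quad w_{s'} \bar{w}_s, \quad w_{s'} w_{s''} \bar{w}_s, \quad z_j^i \, \bar{w}_s \quad (i \geq 1).\]
This gives a decomposition with $g_s(0)=0$. We choose one for each element of a basis of $\mathcal{T}$, extend linearly, and average over the torus. The Lie derivative of $\Omega$ along $X_h$ is $\ddb h$, so that of $\Omega^n$ is $(\Delta h) \, \Omega^n = 0$. \qed \medskip

For small $h \in \mathcal{T}$, let $F_h$ be the time one flow of $-X_h$. Its inverse is $F_{-h}$. On $B_1$ it has the form $(z_j e^{\phi_j},w+\psi)$, where $\phi_j$ and $\psi$ are holomorphic, depend smoothly on $h$, and vanish for $h=0$; moreover, $\psi(0) = 0$. Smooth forms on $\mathbb{C}^n$ have bounded $\Omega$-norm on $B_1$, and $|z|+|w| \leq C\rho$ there. Consequently, $F_h^* \Omega^n = \Omega^n$, and
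\begin{equation}
\label{distortion}
|F_h^* \Omega - \Omega| + \Big| \frac{\rho \circ F_h}{\rho} - 1 \Big| + \sum_j \Big| \frac{r_j \circ F_h}{r_j} - 1 \Big| \leq C \, |h|.
\end{equation}

\section{An estimate for the angular derivatives}
\label{angular}

A \emph{$K$-solution} on $B_R$ is a bounded smooth real function $u$ on $B_R \setminus D$ such that $\omega_u = \Omega + \ddb u$ satisfies
\[\omega_u^n = \Omega^n, \qquad K^{-1} \, \Omega \leq \omega_u \leq K \, \Omega.\]

\begin{lemma}
\label{difference}
If $v = u-u'$ is the difference of two $K$-solutions on $B_R$, and $R'<R$, then
\[\sup_{B_{R'}} |v| + \|\nabla v\|_{L^2(B_{R'})} + \|\partial\bar{\partial} v\|_{L^2(B_{R'})} \leq C \, \|v\|_{L^1(B_R)}.\]
\end{lemma}

\textbf{Proof.}
Write $\omega = \omega_u$ and $\omega' = \omega_{u'}$. Then $\mathcal{L}_T v = 0$ for $T = \frac1n \sum_{i=0}^{n-1} \omega^i \wedge \omega'^{\,n-1-i}$, so (\ref{moser}) bounds the first two terms. Let $\Xi = \sum_{i=0}^{n-2} \omega^i \wedge \omega'^{\,n-2-i}$, and let $\lambda_i$ be the eigenvalues of $\omega'$ with respect to $\omega$. Their product is $1$. Therefore,
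\[-(\ddb v)^2 \wedge \Xi = -(\omega-\omega') \wedge (\omega^{n-1} - \omega'^{\,n-1}) = \frac1n \sum_i \frac{(\lambda_i-1)^2}{\lambda_i} \, \Omega^n.\]
We multiply by $\chi_i \eta^2$, where $\eta$ is a cutoff function, and integrate by parts. The term containing $\nabla \chi_i$ tends to zero, because $\nabla v \in L^2_{\rm loc}$ and $\partial\bar{\partial} v$ is bounded. This leaves
\[\int \eta^2 \, |\partial\bar{\partial} v|^2 \leq C \int \eta \, |\nabla \eta| \, |\nabla v| \, |\partial\bar{\partial} v|,\]
and the Cauchy-Schwarz inequality finishes the proof. \qed

\begin{lemma}
\label{tangential}
Let $u$ be a $K$-solution on $B_R$, and let $Y,Y'$ be logarithmic fields on $B_{R'}$, $R'<R$, with $\|Y\|,\|Y'\| \leq 1$. Then
\[\|Yu\|_{L^2(B_{R'})} + \|Y'Yu\|_{L^2(B_{R'})} \leq C \, \|u\|_{L^1(B_R)}.\]
In particular, $[u] \leq C \, \|u\|_{L^1(B_2)}$ for a $K$-solution on $B_2$.
\end{lemma}

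\textbf{Proof.}
Let $f$ be one of the functions $z_j \, \partial u/\partial z_j$ or $\partial u/\partial w_s$. It suffices to bound $f$ in $W^{1,2}(B_{R'})$. We have $|f| \leq C \, |\nabla u|$ and $|\bar{\partial} f| \leq C \, |\partial\bar{\partial} u|$, so Lemma \ref{difference} with $u'=0$ bounds $f$ and $\bar{\partial} f$ in $L^2$ on interior balls. Since $\Omega$ is K\"ahler, $\|\partial(\chi_i \eta f)\|_{L^2} = \|\bar{\partial}(\chi_i \eta f)\|_{L^2}$ for a cutoff function $\eta$. By Proposition \ref{gradient}, $\eta f$ is bounded, so we may let $i \to \infty$. \qed \medskip

The nonlinearity of the equation enters through the quantities
\[Q_{jk}(u) = [u]_j \, [u]_k, \qquad Q_I(u) = 0 \quad \text{for } |I| \leq 1.\]
We also put $e_I(u) = [u]_I + Q_I(u)$.

\begin{proposition}
\label{almost.harmonic}
Let $u$ be a $K$-solution on $B_1$ with $[u] \leq 1$. Then, for every $I$,
\begin{align*}
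\|\nabla \Theta_I u\|_{L^1(B_{1/2})} &\leq C \, e_I(u), \\
\|\Theta_I (u-Hu)\|_{L^1(B_\tau)} &\leq C \, [u]^\sigma \, [u]_I + C \, Q_I(u).
\end{align*}
\end{proposition}

\textbf{Proof.}
Let $\omega = \omega_u$, and let $T$ be either $\omega^{n-1}$ or $\frac1n \sum_i \omega^i \wedge \Omega^{n-1-i}$. By Lemma \ref{difference}, $\|T-\Omega^{n-1}\|_{L^2(B_{3/4})} \leq C \, [u]$. Since $H$ is bounded and fixes harmonic functions, Proposition \ref{approximation} gives
\begin{equation}
\label{two.bounds}
\begin{aligned}
\|\nabla v\|_{L^1(B_{1/2})} &\leq C \, \|v\|_{L^1(B_{3/4})} + C \, \|\mathcal{L}_T v\|_{L^1(B_{3/4})}, \\
\|v-Hv\|_{L^1(B_\tau)} &\leq C \, [u]^\sigma \, \|v\|_{L^1(B_{3/4})} + C \, \|\mathcal{L}_T v\|_{L^1(B_{3/4})}
\end{aligned}
\end{equation}
for every bounded smooth $v$ on $B_{3/4} \setminus D$. For $I = \emptyset$, we take $v=u$ and the second choice of $T$.

Let $S_j^t$ be the rotation of $z_j$ by the angle $t$. Then $u \circ S_j^t$ is a $K$-solution, and $\|u \circ S_j^t - u\|_{L^1(B_1)} \leq |t| \, [u]_j$. Lemma \ref{difference} and Fatou's lemma show that, on $B_{3/4}$,
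\begin{equation}
\label{first.derivative}
|t|^{-1} \, \|(S_j^t)^* \omega - \omega\|_{L^2} + \sup |\Theta_j u| + \|\partial\bar{\partial} \Theta_j u\|_{L^2} \leq C \, [u]_j.
\end{equation}
Differentiating the equation, we obtain $\ddb \Theta_j u \wedge \omega^{n-1} = 0$ off $D$. Hence (\ref{two.bounds}), with $T = \omega^{n-1}$, settles the case $I = \{j\}$.

For $I = \{j,k\}$, consider the function $v_t = t^{-1} \, \big( (\Theta_k u) \circ S_j^t - \Theta_k u \big)$, which is bounded on $B_{3/4}$. It satisfies
\[\ddb v_t \wedge \omega^{n-1} = (S_j^t)^*(\ddb \Theta_k u) \wedge \frac{\omega^{n-1} - (S_j^t)^* \omega^{n-1}}{t}.\]
By (\ref{first.derivative}), the right hand side has $L^1(B_{3/4})$ norm at most $C \, [u]_j \, [u]_k$. As $t \to 0$, we have $v_t \to \Theta_{jk} u$ in $L^1$ and smoothly off $D$. We apply (\ref{two.bounds}) to $v_t$ and pass to the limit. \qed

\section{A decay estimate}
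\label{decay}

Let $u$ be a $K$-solution on $B_1$ with $[u]$ small, and let $h = \Pi u$. Since $\Pi$ commutes with the rotations,
\begin{equation}
\label{size.h}
|\Theta_I h| \leq C \, [u]_I.
\end{equation}
We define a function $u^+$ on $B_1 \setminus D$ by
\[u^+ = \tau^{-2} \, \big( (\rho^2+u) \circ F_h - \rho^2 - p_h \big) \circ \delta_\tau.\]
Then
\begin{equation}
\label{pullback}
\omega_{u^+} = \tau^{-2} \, (F_h \circ \delta_\tau)^* \omega_u.
\end{equation}
By (\ref{distortion}), $u^+$ is a $K'$-solution with $K' = (1+C[u]) \, K$. The next result shows that $L$ is the linearization of the map $u \mapsto u^+$, with separate control of each angular derivative.

\begin{proposition}
\label{one.step}
If $[u]$ is sufficiently small, then for every $I$
\[[u^+ - Lu]_I \leq C \, [u]^\sigma \, [u]_I + C \sum_{J \supseteq I} Q_J(u).\]
\end{proposition}

\textbf{Proof.}
Put $\mathcal{R}(h) = \rho^2 \circ F_h - \rho^2 + X_h(\rho^2)$. By Lemma \ref{gauge},
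\[u^+ - Lu = \tau^{-2} \, \big( (u-Hu) + \mathcal{R}(h) + (u \circ F_h - u) \big) \circ \delta_\tau.\]
It is enough to show that $\Theta_I$ of each of the three terms has $L^1(B_\tau)$ norm at most $C \, [u]^\sigma \, [u]_I + C \, Q_I(u)$. For the first term, this is Proposition \ref{almost.harmonic}.

The map $\mathcal{R}$ is smooth from a neighborhood of $0$ in $\mathcal{T}$ to $C^0(\bar{B}_\tau)$, and it vanishes at $0$ together with its differential. For a rotation $S$ we have $F_{h \circ S} = S^{-1} \circ F_h \circ S$, hence $\mathcal{R}(h) \circ S = \mathcal{R}(h \circ S)$. Differentiating in $S$ gives
\begin{align*}
\Theta_j \mathcal{R}(h) &= d\mathcal{R}_h(\Theta_j h), \\
\Theta_{jk} \mathcal{R}(h) &= d\mathcal{R}_h(\Theta_{jk} h) + d^2 \mathcal{R}_h(\Theta_j h,\Theta_k h).
\end{align*}
By (\ref{size.h}), $|\Theta_I \mathcal{R}(h)| \leq C \, [u] \, [u]_I + C \, Q_I(u)$ for all $I$.

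For the third term, define a vector field $Y(h,h')$ on $B_{1/2}$ by
\[\frac{d}{dt} F_{h+th'} \Big|_{t=0} = Y(h,h') \circ F_h.\]
This is a logarithmic field. It is smooth in $h$, linear in $h' \in \mathcal{T}$, and equivariant under rotations. Let $Y_j = Y(h,\Theta_j h)$. Differentiating the equivariance relation as above, we obtain
\begin{equation}
\label{size.Y}
\|Y_j\| \leq C \, [u]_j, \qquad \|\Theta_k Y_j - Y_j \Theta_k\| \leq C \, e_{jk}(u) \quad (j \neq k).
\end{equation}
If $v$ is smooth off $D$, then $v \circ F_h \circ S = (v \circ S) \circ F_{h \circ S}$, so that
\[\Theta_j (v \circ F_h) = (\Theta_j v + Y_j v) \circ F_h.\]
It follows that $\Theta_I(u \circ F_h) = (\Theta_I u + E_I) \circ F_h$, where $E_\emptyset = 0$, $E_j = Y_j u$, and
\[E_{jk} = Y_j \Theta_k u + Y_k \Theta_j u + (\Theta_k Y_j - Y_j \Theta_k) u + Y_k Y_j u.\]
By (\ref{size.Y}), Lemma \ref{tangential}, and Proposition \ref{almost.harmonic},
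\[\|E_I\|_{L^1(B_{2\tau})} \leq C \, [u] \, [u]_I + C \, Q_I(u).\]
The maps $F_{th}$, $0 \leq t \leq 1$, preserve volume and send $B_\tau \setminus D$ into $B_{2\tau} \setminus D$. Hence the same bound holds for $E_I \circ F_h$ on $B_\tau$. Integrating along the flow, we also get
\[\|(\Theta_I u) \circ F_h - \Theta_I u\|_{L^1(B_\tau)} \leq C \, |h| \, \|\nabla \Theta_I u\|_{L^1(B_{2\tau})} \leq C \, [u] \, e_I(u).\]
This gives the required bound for the third term. \qed

\begin{proposition}
\label{iteration}
Given $K$, there are $\varepsilon,C>0$ with the following property. If $u$ is a $K$-solution on $B_1$ with $[u] \leq \varepsilon$, then the recursion $u_0 = u$, $u_{m+1} = u_m^+$ defines a sequence of $2K$-solutions, and
\[e_I(u_m) \leq C \sum_{J \supseteq I} \tau^{m(2-\gamma_J)} \, e_J(u)\]
for all $m$ and $I$. In particular, $\sum_m [u_m] \leq C \, [u]$.
\end{proposition}

\textbf{Proof.}
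Let $A \geq 1$ be a constant to be chosen, and assume that $A \, [u] \leq 1$. The constants below do not depend on $A$, and Proposition \ref{one.step} is used with $2K$ in place of $K$. Put
\[c_I = [u]_I + A \, Q_I(u), \qquad b_I(m) = \sum_{J \supseteq I} \tau^{m(2-\gamma_J)} \, c_J.\]
For $I \subseteq J$ we have $c_J \leq 2 c_I$ and $b_J(m) \leq b_I(m)$. Let $\gamma = \max_j \gamma_j$ and $\kappa = 2-2\gamma > 0$. Then $b_j(m) \leq C \, \tau^{m(2-\gamma_j-\gamma)} \, [u]_j$, and therefore
\begin{equation}
\label{b.bounds}
b_\emptyset(m) \leq C \, \tau^{m\kappa} \, [u], \qquad b_j(m) \, b_k(m) \leq C A^{-1} \, \tau^{m\kappa} \, b_{jk}(m).
\end{equation}
Since $\gamma_J$ increases with $J$, Proposition \ref{linear.decay} provides a constant $C_0 \geq 1$ such that, for all $i,m \geq 0$,
\begin{equation}
\label{propagation}
[f]_I \leq b_I(i) \text{ for all } I \quad \Longrightarrow \quad [L^m f]_I \leq C_0 \, b_I(i+m) \text{ for all } I.
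\end{equation}

We claim that $u_m$ is a $2K$-solution with $[u_m]_I \leq 2C_0 \, b_I(m)$ for all $I$. This is clear for $m=0$. Suppose that it holds for all indices $i<m$. By (\ref{b.bounds}), $\sum_{i<m} [u_i] \leq C \, [u]$. Hence, if $\varepsilon$ is small, $u_m$ is defined and is a $2K$-solution. By Proposition \ref{one.step} and (\ref{b.bounds}), the errors $g_i = u_{i+1} - Lu_i$ satisfy
\[[g_i]_I \leq C \, \big( [u]^\sigma + A^{-1} \big) \, \tau^{i\sigma\kappa} \, b_I(i)\]
for $i<m$. We insert this into the identity
\begin{equation}
\label{duhamel}
u_m = L^m u + \sum_{i<m} L^{m-1-i} g_i.
\end{equation}
Using (\ref{propagation}) and $b_I(m-1) \leq \tau^{-2} \, b_I(m)$, we obtain
\[[u_m]_I \leq \big( C_0 + C \, [u]^\sigma + C A^{-1} \big) \, b_I(m).\]
The claim follows if we first choose $A$ large and then $\varepsilon$ small. By (\ref{b.bounds}), we also have $Q_I(u_m) \leq C \, b_I(m)$. As $c_J \leq A \, e_J(u)$, the proposition is proved. \qed \medskip

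Let $G_m = F_{\Pi u_m} \circ \delta_\tau$, so that $G_m^* \omega_{u_m} = \tau^2 \, \omega_{u_{m+1}}$. By (\ref{distortion}), after decreasing $\varepsilon$, we have
\begin{equation}
\label{total.distortion}
\tfrac12 \, \tau^m f \leq f \circ G_0 \circ \dots \circ G_{m-1} \leq 2 \, \tau^m f \quad \text{on } B_1, \quad \text{for } f \in \{\rho,r_1,\dots,r_\ell\}.
\end{equation}

\section{An estimate for the curvature tensor}
\label{curvature}

\begin{proposition}
\label{regularity}
Given $K$, there are $\varepsilon,C>0$ with the following property. If $u$ is a $K$-solution on $B_1$ with $[u] \leq \varepsilon$, then
\[|\Rm(\omega_u)|(x) \leq C \sum_I e_I(u) \, \mu_I(x)\]
at every point $x \in B_{1/2} \setminus D$ whose $w$-coordinates vanish.
\end{proposition}

\textbf{Proof.}
We fix $n$ and argue by induction on $\ell$. If $\ell=0$, the Evans-Krylov and Schauder estimates bound all derivatives of $\omega_u$ on interior balls. Thus $u$ solves a linear equation $\mathcal{L}_T u = 0$ whose coefficients have bounded derivatives. Consequently,
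\begin{equation}
\label{smooth.case}
\|u\|_{C^5(B_{1/2})} \leq C \, \|u\|_{L^1(B_1)},
\end{equation}
which implies the assertion.

Now let $\ell \geq 1$, and let $u_m$ be as in Proposition \ref{iteration}. Put $x_0 = x$, and define $x_{m+1} = G_m^{-1}(x_m)$ as long as $\rho(x_m) < \tau/4$. By (\ref{distortion}) and (\ref{total.distortion}), this process stops at an index $m$ for which $\tau/4 \leq \rho(x_m) < 1/2$. Since $\rho(x)^2 = \sum_j r_j(x)^2$, (\ref{total.distortion}) also gives
\[\max_j r_j(x_m) \geq \frac{\rho(x_m)}{4\sqrt{\ell}} \geq \frac{\tau}{16\sqrt{\ell}}.\]

Choose $\Gamma \geq 2$ so that, in each of the two-dimensional cone factors, a disk of radius $s$ whose center has distance at least $\Gamma s$ from the apex is a Euclidean disk. Consider the $\ell+1$ numbers
\[s = \frac{\tau}{16 \, \Gamma \sqrt{\ell}} \, \big( 4 \, \Gamma \sqrt{\ell} \big)^{-i}, \qquad i = 0,\dots,\ell.\]
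The corresponding intervals $(s/(4\sqrt{\ell}),\Gamma s)$ are disjoint, so one of them contains none of the $r_j(x_m)$. We fix this $s$, and let $\mathcal{S}$ be the set of $j$ with $r_j(x_m) \leq s/(4\sqrt{\ell})$. Then $|\mathcal{S}| < \ell$.

Let $y$ be obtained from $x_m$ by setting $z_j=0$ for $j \in \mathcal{S}$. For $j \notin \mathcal{S}$ we replace $z_j$ by the flat coordinate $\xi_j - \xi_j(y)$, and we replace $w$ by $w-w(y)$. After rescaling, this identifies the ball of radius $s$ about $y$, which lies in $B_1$, with the unit ball in the model whose cone factors are indexed by $\mathcal{S}$. The point $x_m$ becomes a point of $B_{1/2}$ whose Euclidean coordinates vanish. The function $s^{-2} u_m$ becomes a $2K$-solution $\tilde{u}$. The fields $\Theta_j$, $j \in \mathcal{S}$, are unchanged, and $s$ is bounded below. Hence $e_I(\tilde{u}) \leq C \, e_I(u_m)$ for $I \subseteq \mathcal{S}$, and $[\tilde{u}] \leq C \, [u]$. If $\varepsilon$ is small, the induction hypothesis yields
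\[|\Rm(\omega_{u_m})|(x_m) \leq C \sum_I e_I(u_m) \, \mu_I(x_m).\]
Note that $\mu_I \leq \mu_J$ on $B_1$ if $I \subseteq J$. Using (\ref{pullback}) and Proposition \ref{iteration}, we conclude that
\[|\Rm(\omega_u)|(x) \leq C \, \tau^{-2m} \, |\Rm(\omega_{u_m})|(x_m) \leq C \sum_J e_J(u) \, \tau^{-m\gamma_J} \, \mu_J(x_m).\]
Finally, $\tau^{-m\gamma_J} \, \mu_J(x_m) \leq C \, \mu_J(x)$ by (\ref{total.distortion}). \qed

\section{Proof of Theorems \ref{main.theorem} and \ref{local.theorem}}
\label{proof}

We first remove the smallness assumption by a blow-up argument. It is modeled on the Liouville theorems in \cite{CW} and \cite{LLZ}.

\begin{proposition}
\label{normalized}
Theorem \ref{local.theorem} holds if $n \geq 2$ and $\omega^n = \Omega^n$.
\end{proposition}

\textbf{Proof.}
The function $f = \operatorname{tr}_\Omega \omega$ is bounded. Differentiating the equation $\log \det (g_{i\bar{j}}) = 0$ twice in flat coordinates gives
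\begin{equation}
\label{bochner}
\Delta_\omega f = \sum g^{i\bar{q}} \, g^{p\bar{j}} \, \partial_k g_{i\bar{j}} \, \partial_{\bar{k}} g_{p\bar{q}} \geq c \, |\nabla \omega|^2,
\end{equation}
where $\nabla$ is the connection of $\Omega$. Let $f^*(t) = \sup_{B_t \setminus D} f$. By Lemma \ref{removable} and the weak Harnack inequality (\cite{GT}, Theorem 8.18),
\[t^{-2n} \int_{B_{2t}} (f^*(4t) - f) \leq C \, (f^*(4t) - f^*(t)).\]
The right hand side tends to zero with $t$. Hence $f \circ \delta_t$ converges to a constant in $L^1_{\rm loc}(\mathbb{C}^n)$.

By the interior estimates, there is a sequence $t_i \to 0$ such that $t_i^{-2} \delta_{t_i}^* \omega$ converges in $C^\infty_{\rm loc}(\mathbb{C}^n \setminus D)$ to a metric $\omega_\infty$. The limit has constant trace and satisfies $\omega_\infty^n = \Omega^n$. By (\ref{bochner}), its coefficients in flat coordinates are constant. A loop around $\{z_j=0\}$ multiplies $d\xi_j$ by $e^{2\pi\sqrt{-1}\beta_j} \neq 1$ and fixes the other coordinate differentials. Thus $\omega_\infty$ is the sum of positive multiples of the forms $\ddb r_j^2$ and a constant Hermitian form in $w$. We can therefore find a linear map $A(z,w) = (c_1 z_1,\dots,c_\ell z_\ell,A'w)$ with $A^* \omega_\infty = \Omega$. It preserves $\Omega^n$.

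The metrics $\omega_i = t_i^{-2} \, (\delta_{t_i} \circ A)^* \omega$ satisfy $\omega_i^n = \Omega^n$ and $K^{-1} \Omega \leq \omega_i \leq K \, \Omega$ for a fixed $K$, and they converge to $\Omega$ off $D$. By Proposition \ref{potential}, $\omega_i = \omega_{v_i}$ for $K$-solutions $v_i$ on $B_3$ with $\|v_i\|_{L^1(B_3)} \to 0$. Fix a large $i$. By Lemma \ref{tangential}, Proposition \ref{regularity} applies to all the translates $v_i(z,w+w_0)$ with $|w_0| \leq \frac12$. Hence $|\Rm(\omega_i)| \leq C \sum_I \mu_I$ on $B_{1/2} \setminus D$. Undoing the fixed map $\delta_{t_i} \circ A$ gives the assertion. \qed \medskip

\textbf{Proof of Theorem \ref{local.theorem}.}
We reduce to Proposition \ref{normalized} in dimension $n+1$ by means of the Calabi ansatz \cite{Calabi}. Suppose that $\operatorname{Ric}_\omega = \lambda \omega$. By Propositions \ref{gradient} and \ref{potential}, after shrinking $U$ we have $\omega = \ddb \varphi$, where $\varphi$ and $|\nabla \varphi|$ are bounded. The function $\log (\omega^n/\Omega^n) + \lambda \varphi$ is bounded and pluriharmonic off $D$, so it extends pluriharmonically across $D$. Thus $\omega^n = |f|^2 \, e^{-\lambda\varphi} \, \Omega^n$ near $0$, where $f$ is holomorphic and has no zeros.

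Let $\zeta$ be a new complex variable with $|\zeta|<1$, and put $t = \varphi + \zeta + \bar{\zeta}$. Choose $t_0 < \inf t$, and a function $\Psi$ with
\[\Psi'(t) = \Big( (n+1) \int_{t_0}^t e^{\lambda s} \, ds \Big)^{\frac{1}{n+1}}.\]
Then $(\Psi')^n \, \Psi'' = e^{\lambda t}$, and $\Psi',\Psi''$ lie between positive constants on the range of $t$. Since $|\nabla\varphi|$ is bounded, the metric
\[\tilde{\omega} = \ddb \Psi(t) = \Psi' \, \omega + \Psi'' \, \sqrt{-1} \, (\partial\varphi + d\zeta) \wedge (\bar{\partial}\varphi + d\bar{\zeta})\]
is uniformly equivalent to $\Omega + \sqrt{-1} \, d\zeta \wedge d\bar{\zeta}$. The ratio of the two volume forms is $|f e^{\lambda\zeta}|^2$. Near the origin, we replace $\zeta$ by the coordinate $\zeta' = f \int_0^\zeta e^{\lambda s} \, ds$. Then $\tilde{\omega}$ is uniformly equivalent to $\Omega + \sqrt{-1} \, d\zeta' \wedge d\bar{\zeta}'$ and has the same volume form. By Proposition \ref{normalized}, $|\Rm(\tilde{\omega})| \leq C \sum_I \mu_I$ near the origin.

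It remains to compare the two curvature tensors. About a point of $U \setminus D$, choose holomorphic coordinates $y$ such that $\varphi = 2 \operatorname{Re} P(y) + |y|^2 + O(|y|^4)$ with $P$ holomorphic, and use $\zeta + P(y)$ as the last coordinate. At $y=0$, every antiholomorphic first derivative of $\partial_{y_i} \partial_{y_k} \Psi(t)$ vanishes. Hence the components of the curvature in the $y$-directions are
\[\tilde{R}_{i\bar{j}k\bar{l}} = -\partial_i \partial_{\bar{j}} \partial_k \partial_{\bar{l}} \Psi(t) = \Psi' \, R_{i\bar{j}k\bar{l}} - \Psi'' \, (\delta_{ij} \delta_{kl} + \delta_{il} \delta_{kj}).\]
Since $\tilde{g}_{i\bar{j}} = \Psi' \, \delta_{ij}$ there, we obtain $|\Rm(\omega)| \leq C + C \, |\Rm(\tilde{\omega})|$. \qed \medskip

\textbf{Proof of Theorem \ref{main.theorem}.}
By the corollary to Theorem A in \cite{GP}, if $K_M + \sum_j (1-\beta_j) D_j$ is numerically trivial, then every K\"ahler class contains a unique Ricci flat metric with cone angles $2\pi\beta_j$. We apply Theorem \ref{local.theorem} at each point of $D$, and (\ref{main.estimate}) follows by compactness. If $\beta \leq \frac12$, all the $\mu_j$ are equal to $1$. In general, the volume form is locally comparable to $\prod_j r_j \, dr_j \, d\theta_j$ times Lebesgue measure in $w$. Therefore $\mu_I \in L^p$ as soon as $p \, \gamma_j < 2$ for all $j$. For $\beta > \frac12$, this is the condition $p < \frac{2\beta}{2\beta-1}$. \qed

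\section{Proof of Theorem \ref{example}}
\label{sharpness}

Let $n=\ell=2$ and $1 < a_1,a_2 < 2$. The function $h = \operatorname{Re}(z_1 \bar{z}_2)$ is harmonic of degree $d = a_1+a_2 = 4-\gamma_1-\gamma_2$, and $Lh = \tau^{d-2} h$. We will perturb a small multiple of $h$ to a solution.

Fix $0 < \alpha < \min_j (a_j-1)$. We use the Schauder estimate of \cite{GS} in the form given in \cite{dBE}, Theorem 1.1. It implies that, if $v \in W^{1,2}(B_4)$ and $\Delta v = f \in C^\alpha(B_4)$, then the components of $\ddb v$ in the coframe $dr_j + \sqrt{-1} \, \beta_j r_j \, d\theta_j$ are bounded in $C^\alpha(B_2)$ by $C \, (\|f\|_{C^\alpha} + \|v\|_{L^2})$. For $f \in C^\alpha(B_2)$, let $\mathcal{G}f$ be obtained by applying a bounded extension operator to $f$ and solving the Dirichlet problem on $B_4$ with zero boundary values. The function $u = \varepsilon h + \mathcal{G}f$ satisfies $\omega_u^2 = \Omega^2$ on $B_2 \setminus D$ if and only if
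\[f = -\big( \ddb (\varepsilon h + \mathcal{G}f) \big)^2 / \Omega^2.\]
For small $\varepsilon$, the contraction principle gives a solution with $\|f\|_{C^\alpha(B_2)} \leq C\varepsilon^2$. By elliptic regularity, $u$ is smooth off $D$. Thus $u$ is a $2$-solution on $B_2$ with $\sup |u-\varepsilon h| \leq C\varepsilon^2$, and $[u] \leq C\varepsilon$ by Lemma \ref{tangential}.

Propositions \ref{iteration} and \ref{one.step} give
\[[u_m] \leq C \, \varepsilon \, \tau^{m(d-2)}, \qquad [u_{m+1} - Lu_m] \leq C \, [u_m]^{1+\sigma}.\]
Every nontrivial pair $(\nu,q)$ has degree at least $d$. Hence (\ref{block}) and (\ref{powers}) show that $L^m$ has norm at most $C \, \tau^{m(d-2)}$ on $L^1(B_1)$. Using (\ref{duhamel}), we find that the functions $v_m = \varepsilon^{-1} \, \tau^{-m(d-2)} \, u_m$ satisfy
\[\|v_m - h\|_{L^1(B_1)} \leq C \, \varepsilon^\sigma\]
for all $m$.

Fix a point $y \in B_{1/2} \setminus D$. By (\ref{smooth.case}), the $v_m$ are uniformly bounded in $C^5$ near $y$. By interpolation, $v_m \to h$ in $C^4$ near $y$ as $\varepsilon \to 0$, uniformly in $m$. In flat coordinates,
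\[\frac{\partial^4 h}{\partial \xi_1^2 \, \partial \bar{\xi}_2^2} = \frac12 \, a_1 (a_1-1) \, a_2 (a_2-1) \, \xi_1^{a_1-2} \, \bar{\xi}_2^{a_2-2} \neq 0.\]
The component $R_{1\bar{2}1\bar{2}}$ of the curvature of $\omega_{u_m}$ at $y$ is minus the same derivative of $u_m$, up to an error $O([u_m]^2)$. We may thus fix $\varepsilon$ so that $|\Rm(\omega_{u_m})|(y) \geq c \, \tau^{m(d-2)}$ for all $m$, with $c>0$. By (\ref{total.distortion}), the points $y_m = G_0 \circ \dots \circ G_{m-1}(y)$ tend to $0$, and $r_1(y_m)$ and $r_2(y_m)$ are comparable to $\tau^m$. Therefore,
\[|\Rm(\omega_u)|(y_m) \geq c' \, \tau^{m(d-4)} \geq c'' \, \mu_1(y_m) \, \mu_2(y_m).\]
This proves Theorem \ref{example}. \qed

\appendix

\section{Two auxiliary results}

The first result is a variant of a calculation in the appendix of \cite{Brendle}. The second is standard.

\begin{proposition}
\label{gradient}
Let $v$ be smooth on $B_R \setminus D$, and suppose that $v$ and $|\partial\bar{\partial} v|$ are bounded. Then $|\nabla v|$ is bounded on $B_{R'} \setminus D$ for every $R'<R$.
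\end{proposition}

\textbf{Proof.}
Freeze all variables except $z_j$. On the resulting punctured disk, $|\partial^2 v/\partial z_j \partial \bar{z}_j| \leq C \, |z_j|^{2\beta_j-2}$. The logarithmic potential of such a density is bounded. Subtracting it from $v$ leaves a bounded harmonic function, which extends over the puncture. Hence, at points of $B_{R'}$,
\[\Big| \frac{\partial v}{\partial z_j} \Big| \leq C + C \int_{\mathbb{C}} \frac{|\zeta|^{\beta_j-2}}{|\zeta-z_j|} \, dA(\zeta) \leq C \, |z_j|^{\beta_j-1},\]
where we have used that $|\zeta|^{2\beta_j-2} \leq C \, |\zeta|^{\beta_j-2}$ on the disk. The derivatives $\partial v/\partial w_s$ are bounded by the interior gradient estimate in one complex variable. \qed

\begin{proposition}
\label{potential}
Let $\mathbb{B}' \Subset \mathbb{B}$ be Euclidean balls in $\mathbb{C}^n$. If $\vartheta$ is a smooth closed real $(1,1)$-form on $\mathbb{B} \setminus D$ with $|\vartheta| \leq K$, then $\vartheta = \ddb v$ on $\mathbb{B}' \setminus D$ for a bounded smooth function $v$. If a sequence of such forms $\vartheta_i$ tends to zero pointwise, the potentials can be chosen so that $v_i \to 0$ in $L^1(\mathbb{B}',\Omega^n)$.
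\end{proposition}

\textbf{Proof.}
The coefficients of $\vartheta$ are Lebesgue integrable. Since $\nabla \chi_i \to 0$ in $L^1$, the form $\vartheta$ is closed as a current on $\mathbb{B}$. So it has a potential $v$, which is smooth off $D$. For a suitable $C$, both $C\rho^2+v$ and $C\rho^2-v$ agree almost everywhere with plurisubharmonic functions. By the mean value inequality, $\sup_{\mathbb{B}' \setminus D} |v|$ is bounded in terms of $K$ and the Lebesgue $L^1$ norm of $v$ on a slightly larger ball.

For the second assertion, note that the coefficients of $\vartheta_i$ tend to zero in $L^1$ by dominated convergence. Let $v_i'$ be the Newtonian potential of the Euclidean trace of $\vartheta_i$ on $\mathbb{B}$. Then $v_i' \to 0$ in $L^1_{\rm loc}$. The closed forms $\vartheta_i - \ddb v_i'$ have harmonic coefficients in the Euclidean sense and tend to zero as distributions, hence in $C^\infty_{\rm loc}(\mathbb{B})$. By the smooth $\partial\bar{\partial}$-lemma and the open mapping theorem, they have potentials $v_i''$ tending to zero in $C^\infty_{\rm loc}(\mathbb{B})$. The functions $v_i = v_i'+v_i''$ tend to zero in measure on $\mathbb{B}'$, and they are uniformly bounded there by the first part. Hence they tend to zero in $L^1(\mathbb{B}',\Omega^n)$. \qed

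\end{document}
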